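\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\bs{\mathbf s}
\def\SL{\mathrm{SL}_2}
\def\diag{\operatorname{diag}}
\def\eps{\varepsilon}

\title{\bf Divisors of Palindromes\\ Beyond the Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\it Sums are not set as a test on Erasmus.}

\begin{abstract}
There are about $x^{1/2}$ palindromes up to $x$. In every sufficiently
large base we count their divisors up to $x^{1/2+\delta}$, where $\delta>0$
is absolute. This gives an asymptotic formula for the divisor function over
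palindromes coprime to $g^3-g$, where $g$ is the base, and the order of
magnitude of the number of such palindromes that are sums of two squares.
It also shows that a positive proportion of palindromes have a prime factor
exceeding $x^{1/2}$ by a fixed power of $x$.
\end{abstract}

\section{Introduction}

Let $g\ge2$ be an integer. A natural number
$$
n=\sum_{t=0}^{L-1}a_tg^t,\qquad 0\le a_t<g,\quad a_{L-1}\ne0,
$$
is a {\it palindrome\/} in base $g$ when $a_t=a_{L-1-t}$ for all $t$. We write
$\cP_L$ for the set of palindromes with $L$ digits and $\cP(x)$ for the set
of those up to $x$. The primes dividing $g^3-g$ behave exceptionally, and as
usual we remove them by putting
$$
\cP^*(x)=\{n\in\cP(x)\,|\,\gcd(n,M)=1\},\qquad M=4(g^3-g).
$$
Both $\cP(x)$ and $\cP^*(x)$ have cardinality of order $x^{1/2}$.

An integer $d$ much larger than $x^{1/2}$ typically divides no element of
$\cP(x)$, so the multiples of such integers can only be counted on average
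over $d$. Our main result, Theorem~\ref{thm:main}, does this for
$d\le x^{1/2+\delta}$, and it allows $d$ to be confined to the multiples of
an integer $q\le x^\delta$. Here $\delta>0$ is absolute, and $g$ is any base
larger than an absolute constant. For these bases we deduce the following
as $x\to\infty$. First, the divisor function $\tau$ satisfies
$$
\sum_{n\in\cP^*(x)}\tau(n)\sim\frac{\varphi(M)}M\,\#\cP^*(x)\log x;
$$
Theorem~\ref{thm:tau} gives the second term and an error estimate.
Next, by Theorem~\ref{thm:squares},
$$
\#\{n\in\cP^*(x)\,|\,\text{$n$ is a sum of two squares}\}
\asymp\frac{\#\cP^*(x)}{\sqrt{\log x}}.
$$
Finally, for an absolute $\eta>0$, at least one seventh of the elements of
$\cP^*(x)$ have a prime factor larger than $x^{1/2+\eta}$, while a positive
proportion have none larger than $x^{1/2-\eta}$ (Theorem~\ref{thm:largest}).
The method also gives a power saving in sums of Fourier coefficients of cusp
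forms over palindromes (Corollary~\ref{cor:cusp}). The results on $\tau$ and
on large prime factors correspond to Hooley's theorems \cite{Ho1,Ho2} on the
equally sparse values of a quadratic polynomial.

The distribution of palindromes in congruence classes was first studied by
Banks, Hart and Sakata \cite{BHS}, who deduced that almost all palindromes are
composite and pointed to the need for stronger distribution estimates. Banks
and Shparlinski \cite{BS} found palindromes $n$ with a prime factor of size at
least $(\log n)^{2+o(1)}$. Col \cite{Co} reached moduli up to a small power of
$x$, and Tuxanidy and Panario \cite{TP} reached $x^{1/5-\eps}$ in every base,
which gave them palindromes with at most six prime factors. Square divisors
have been treated by Johnston and Kerr \cite{JK} and by Tuxanidy \cite{Tu}.
We know of no earlier asymptotic count of the divisors of palindromes of size
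near $x^{1/2}$.

In a large base, Fourier analysis misses the bound we need by only a small
power of $x$, so it suffices to save a power that does not depend on $g$. The
frequencies that matter form the graph of digit reversal, and we follow this
graph by a random walk on a space of lattices over $\R\times\Q_g$. In
Section~3 we prove that the walk attains almost full dimension, uniformly in
$g$. The plan of raising the dimension of such a walk by slicing at several
scales is due to B\'enard and He \cite{BH} and B\'enard, He and Zhang
\cite{BHZ}, following \cite{BFLM}. Khalil and Luethi \cite{KL} used $p$-adic
places for walks attached to fractals, and our use of entropy is in the spirit
of Hochman \cite{Hoc}. We need none of the theorems of those papers. In place
of a projection theorem we use an extremal argument and a sum-product estimate
for a single digit.

Throughout, $e(\theta)=\exp(2\pi i\theta)$, and $\|\theta\|$ is the distance
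from $\theta$ to $\Z$. In Sections 2 and 3, implied constants are independent
of $g$ unless a subscript says otherwise. From Section 4 on, implied constants
and the small positive constant $\sigma$, which may change from line to line,
can depend on $g$ and on other fixed parameters. Constants implied in
exponents are always absolute.

\section{Preliminary Estimates}

Given $L\ge0$, write $L=2k+\nu$ with $k$ even and $0\le\nu\le3$, and put
$v_t=g^t+g^{L-1-t}$ for $0\le t<k$. Define
$$
\psi(\theta)=\frac1g\left|\sum_{a=0}^{g-1}e(a\theta)\right|,\qquad
w(\theta)=\left(1+\frac{g^2\sin^2\pi\theta}9\right)^{-1/2}
\asymp\frac1{1+g\|\theta\|},
$$
$$
\Psi_L(\alpha)=\prod_{0\le t<k}\psi(\alpha v_t),\qquad
\Phi_L(\alpha)=\prod_{0\le t<k}w(\alpha v_t).
$$
The product $\Psi_L$ appears in \cite{BHS}, and part (iii) below is an $L^1$
bound of the kind familiar from work on restricted digits, such as \cite{Ma}.

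\begin{lem}\label{lem:w}
{\rm(i)} We have $\psi(\theta)<w(\theta)$ for $\theta\notin\Z$.

{\rm(ii)} There is a random integer $a$ with finite mean absolute value such
that $w(\theta)$ is the expectation of $e(a\theta)$.

{\rm(iii)} With an absolute constant $c_0$, for $0\le r\le k$ and
$\alpha\in\R$ we have
$$
\sum_{j=0}^{g^r-1}\prod_{0\le t<r}w\big((\alpha+jg^{-r})v_t\big)
\le(c_0\log g)^r.
$$
In particular, $\int_0^1\Phi_L(\alpha)\,d\alpha\le g^{-k}(c_0\log g)^k$.
\end{lem}

\begin{proof}
Put $S_t=\sin^2\pi t\theta$. Since $S_g\le2(S_t+S_{g-t})$,
$$
1-\psi^2=\frac4{g^2}\sum_{t=1}^{g-1}(g-t)S_t
\ge\frac{S_g}{g^2}\sum_{t=1}^{g-1}\min\{t,g-t\}\ge\frac29S_g.
$$
Thus $\psi^2/w^2=\psi^2+S_g/9\le(1+\psi^2)/2$, which gives (i). The function
$w$ is smooth, $w(0)=1$, and $w$ is a power series in $\cos2\pi\theta$ with
positive coefficients; this gives (ii). In (iii) we have
$jg^{-r}v_t\equiv jg^{t-r}\pmod1$, so only the factor with $t=0$ depends on
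the top digit of $j$. Its sum over that digit is $O(\log g)$, and we continue
with the next digit in the same way.
\end{proof}

For a matrix $b$, let $|b|$ be the largest absolute value of an entry. Put
$$
u(\alpha)=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\qquad
b_x(\alpha)=\diag(x^{1/2},x^{-1/2})\,u(\alpha).
$$
Let $\Gamma(N)$ be the principal congruence subgroup of level $N$, and let
$\mu_N$ be the invariant probability measure on $\SL(\R)/\Gamma(N)$. We say
that a function $F$ on $\SL(\R)$ has {\it level $N$ and size $H$\/} if
$$
F(b\gamma)=F(b),\qquad|F(b)|\le H,\qquad|F(vb)-F(b)|\le H|v-I|
$$
for all $b,v\in\SL(\R)$ and $\gamma\in\Gamma(N)$. The next lemma is the
standard equidistribution of long closed horocycles.

\begin{lem}\label{lem:horo}
There is an absolute $c_1>0$ such that, if $F$ has level $N$ and size $H$,
then for $x\ge1$,
$$
\frac1N\int_0^NF(b_x(\alpha))\,d\alpha
=\int F\,d\mu_N+O\big(HN^{O(1)}x^{-c_1}\big).
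$$
\end{lem}

\begin{proof}
Let $a=b_x(0)$. Selberg's bound $\lambda_1\ge3/16$ \cite{Se} and the decay of
matrix coefficients \cite{CHH} show that, for $F_1,F_2$ of level $N$ and
size~$1$,
$$
\int F_1(ab)F_2(b)\,d\mu_N(b)=\int F_1\,d\mu_N\int F_2\,d\mu_N+O(x^{-1/5})
$$
uniformly in $N$. Choose $\alpha$ uniformly in $[0,N]$, and choose a lower
triangular matrix $v$ according to a smooth bump of radius $\rho$ about $I$.
The point $vu(\alpha)\Gamma(N)$ then has a density $F_2$ of size
$O((N/\rho)^{O(1)})$. Since $ava^{-1}=I+O(\rho)$, the integral of
$F(ab)F_2(b)$ differs from the average in the lemma by $O(H\rho)$. Now take
$\rho$ to be a small negative power of $x$.
\end{proof}

\section{The Digit Reversal Walk}

Let $\Z_g=\prod_{p|g}\Z_p$, $\Q_g=\prod_{p|g}\Q_p$ and $K=\R\times\Q_g$. For
$y=(y_\infty,y_g)\in K$ put
$$
|y|=\max\big\{|y_\infty|,\ \inf\{g^{-j}\,|\,j\in\Z,\ y_g\in g^j\Z_g\}\big\},
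\qquad
[y]_\ell=\big(\lfloor g^\ell y_\infty\rfloor,\ y_g+g^\ell\Z_g\big).
$$
The function $|\cdot|$ is subadditive and submultiplicative. We call
$[y]_\ell$ a {\it cell}, and we apply this notation entry by entry to vectors,
matrices and polynomials. Let $\varpi=(g^{-1},g)$ and $\kappa=(g^{-1},1)$. The
graph of digit reversal is the set
$$
\cH_k=\left\{\sum_{i<k}c_i\kappa\varpi^i
=\Big(\sum_{i<k}c_ig^{-i-1},\ \sum_{i<k}c_ig^i\Big)
\,\Big|\,0\le c_0,\dots,c_{k-1}<g\right\}.
$$
For $y\in\cH_k$ and $m\le k$, let $y^{(m)}\in\cH_m$ be the element with digits
$c_0,\dots,c_{m-1}$.

Embed $\Lambda=\SL(\Z[1/g])$ diagonally in $\SL(K)$. Every point
$z\in\SL(K)/\Lambda$ has a representative in $\SL(\R)\times\SL(\Z_g)$, unique
up to right multiplication by $\SL(\Z)$. Fix such a representative $b(z)$ with
$|b(z)|$ minimal, and call $|b(z)|$ the {\it height\/} of $z$. By reduction
theory, the lattice $b(z)_\infty\Z^2$ has a nonzero vector of length
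$O(1/|b(z)|)$.

For even $m$ put $a_m=\diag(\varpi^{-m/2},\varpi^{m/2})$. Given a point $z_0$
and $y\in\cH_k$, define
$$
z_m=z_m(y)=a_mu(y^{(m)})z_0 .
$$
If $j$ is even and $s\in\cH_j$ is the {\it block\/} with digits
$c_m,\dots,c_{m+j-1}$, then
\begin{equation}\label{eq:step}
z_{m+j}=a_ju(s)z_m.
\end{equation}

\begin{lem}\label{lem:cusp}
Let $0\le\nu\le3$, $\beta\in\R$ and $z_0=(b_{g^\nu}(\beta),I)\Lambda$. For even
$m$ and $y\in\cH_m$,
$$
z_m(y)=(b_{g^{2m+\nu}}(\theta),I)\Lambda,\qquad
\theta=g^{-m}(\beta+g^{-\nu}y_\infty-y_g).
$$
For $Z\ge1$, the height of this point exceeds $Z$ for only
$O_g((m+1)g^m/Z)$ values of $y$.
\end{lem}

\begin{proof}
The formula follows on multiplying on the right by
$u(-y_g)\diag(g^{m/2},g^{-m/2})\in\Lambda$. We may assume that $Z$ is large in
terms of $g$. If the height exceeds $Z$, a short vector provides integers $d,h$
with
$$
1\le d\ll_g g^m/Z,\qquad h\equiv-dy_g\pmod{g^m},\qquad
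|h+d(\beta+g^{-\nu}y_\infty)|\ll1/Z.
$$
Restrict to $D\le d<2D$, and choose $j\le m$ with $8D\le g^j<8gD$. If two
values of $y$ have the same $y^{(j)}$, their pairs $(d,h)$ and $(d',h')$
satisfy
$$
hd'\equiv h'd\pmod{g^j},\qquad|hd'-h'd|\le4D^2g^{-j}+O(D/Z)<g^j.
$$
Thus $y^{(j)}$ determines $h/d$, and so confines $y_\infty$ to an interval of
length $O_g(1/(DZ))$. This leaves $O_g(D(1+g^m/(DZ)))=O_g(g^m/Z)$ values of
$y$, and we sum over powers $D$ of two.
\end{proof}

The space $\SL(K)/\Lambda$ has three real and three $g$-adic dimensions, so
the exponent $6$ in the next statement corresponds to full dimension.

\begin{prop}\label{prop:cells}
For every $\eta>0$ there is an $\eps>0$ with the following property. Let
$g,\ell_0,k$ be integers with $k$ even and
$\min\{g,\ell_0,k/\ell_0\}\ge1/\eps$, and let $z_0$ be any point. Let
$\cS\subset\cH_k$ have at least $g^{k-\eps\ell_0}$ elements, and suppose that
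$z_m(y)$ has height at most $g^{\eps\ell_0}$ for all $y\in\cS$ and all even
$m\le k$. Then $[b(z_k(y))]_{\ell_0}$ takes at least $g^{(6-\eta)\ell_0}$
values on $\cS$.
\end{prop}

The proof occupies the rest of this section. We write $H$ for Shannon entropy
and $I(\cdot\,;\cdot)$ for mutual information, with logarithms {\it to
base\/}~$g$.

An {\it $\eps$-system\/} consists of $g,\ell_0,k,z_0$ as in the proposition,
together with a random $y\in\cH_k$ that always satisfies the condition on
heights and takes no value with probability greater than $g^{\eps\ell_0-k}$.
Put
$$
E(m,\ell)=H\big([b(z_m)]_\ell\big),\qquad
\omega=\lim_{\eps\to0}\ \inf_{\eps\text{-systems}}\frac{E(k,\ell_0)}{\ell_0}.
$$
The limit exists by monotonicity. Since the uniform distribution on $\cS$
gives an $\eps$-system, it suffices to prove that $\omega\ge6$. Suppose
otherwise, and fix a sequence of $\eps$-systems with $\eps\to0$ and
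$E(k,\ell_0)/\ell_0\to\omega$. All asymptotic notation refers to this
sequence, along which $g\to\infty$. Put $n=\lfloor\ell_0/24\rfloor$. We only
use even times $m\in[k-22n,k]$ and scales $\ell\in[n,32n]$. For these,
$g,\ell,m,z_0,y^{(m)}$ form an $O(\eps)$-system, and therefore
\begin{equation}\label{eq:lower}
E(m,\ell)\ge\omega\ell-o(n).
\end{equation}

We write $A\lesssim B$ for $A\le g^{o(n)}B$, uniformly over all outcomes. We
say that $U$ {\it nearly determines\/} $V$ if each value of $U$ is compatible
with $\lesssim1$ values of $V$; in that case $H(V\,|\,U)=o(n)$. We also use
the following form of Jensen's inequality. If $U$ takes values in a finite set
$S$ and $f$ is a positive function on $S$, then
\begin{equation}\label{eq:gibbs}
\mathbb E\log_gf(U)\le\big(\log_g\#S-H(U)\big)
+\log_g\Big(\frac1{\#S}\sum_{t\in S}f(t)\Big).
\end{equation}

Let $s$ be the block of length $j\in[n,8n]$ that starts at time $m$. Since
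$H(y^{(m+j)})\ge m+j-o(n)$, we have
\begin{equation}\label{eq:block}
H(s\,|\,y^{(m)})\ge j-o(n).
\end{equation}
By {\it copies\/} of $s$ we mean a fixed number of variables that, given
$y^{(m)}$, are independent and distributed as $s$. We denote the tuple of
copies by $\bs$. By \eqref{eq:block}, its entropy is within $o(n)$ of the
maximum and $I(\bs;y^{(m)})=o(n)$. Hence conditioning on $\bs$ changes
entropies and conditional entropies of functions of $y^{(m)}$ by only $o(n)$.

For $t\in[-1,1]\times\Z_g$ put $N(t)=|t_\infty|^{-1}[\Z_g:t_g\Z_g]$, and call
$t$ a {\it near unit\/} if $N(t)\lesssim1$. Given a near unit $t$, the cells
$[v]_\ell$ and $[tv]_\ell$ nearly determine each other. If $s,s'$ are uniform
and independent in $\cH_j$, then on the event $s\ne s'$ the quantity
$|s_\infty-s'_\infty|^{-1/2}$ has mean $O(1)$, and
$[\Z_g:(s_g-s'_g)\Z_g]^{1/2}$ has mean
$\ll\prod_{p|g}(1-p^{-1/2})^{-1}\le g^2$. So
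$\min\{N(s-s'),g^{2j}\}^{1/4}$ has mean $O(g)$. By \eqref{eq:gibbs} and
Markov's inequality, the differences of our copies are therefore all near
units with probability $1-o(1)$. The variables whose entropies we consider
take at most $g^{O(n)}$ values for each $\bs$. We may thus discard the
remaining values of $\bs$ at a cost of $o(n)$, and we do so without comment.

Next we introduce local coordinates. Let $j$ be even, with
$n\le j\le\ell/3\le8n$ and $m+j\le k$. Write $b=b(z_m)$, $b^+=b(z_{m+j})$ and
$C=[b]_{\ell-j}$. For each value of $C$ fix a possible value $b_C$ of $b$ in
that cell, and write
$$
b=(I+W)b_C,\qquad|W|\lesssim g^{-(\ell-j)}.
$$
Define a random quadratic polynomial over $K$ by
$$
p(t)=W_{12}+(W_{22}-W_{11})t-W_{21}t^2.
$$
Then $p(t)$ is the upper right entry of $u(t)Wu(-t)$, and $p'(t)$ is the
difference of the diagonal entries of that matrix. Since
$\operatorname{tr}W=-\det W$ and $2(\ell-j)\ge\ell+j$, the cells $[b]_{\ell'}$
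and $[p]_{\ell'}$ nearly determine each other, given $C$, for every
$\ell'\le\ell+j$.

\begin{lem}\label{lem:slice}
With this notation, put $T=H([p(s)]_{\ell+j}\,|\,[b]_\ell,s)$. Then
$[b^+]_\ell$ nearly determines $[u(s)b]_{\ell-j}$, and
\begin{align}
H([b^+]_\ell\,|\,s)&\ge\tfrac13E(m,\ell-j)+\tfrac23E(m,\ell)+T-o(n),
\label{eq:slice1}\\
T&\ge\tfrac13\big(E(m,\ell+j)-E(m,\ell)\big)-o(n).\label{eq:slice2}
\end{align}
\end{lem}

\begin{proof}
Fix a value of $[b^+]_\ell$ and one outcome $(b_0,b_0^+,s_0)$ having this
value. For any other such outcome, $b^+=vb_0^+$ with $|v-I|\lesssim g^{-\ell}$
and $v_g\equiv I\pmod{g^\ell}$. By \eqref{eq:step},
$$
u(s)b=(I+V)B_0,\qquad I+V=a_j^{-1}va_j,\qquad B_0=u(s_0)b_0\gamma
$$
for some $\gamma\in\Lambda$, and
$$
|V_{12}|\lesssim g^{-\ell-j},\qquad|V_{11}|,|V_{22}|\lesssim g^{-\ell},\qquad
|V_{21}|\lesssim g^{-\ell+j}.
$$
Solving for $\gamma$, we see that $\gamma\in\SL(\Z)$ and $|\gamma|\lesssim1$.
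Hence there are $\lesssim1$ possibilities for $B_0$, each with
$|B_0|\lesssim1$, and the first assertion follows.

If $s$ is also given, then $C$ is nearly determined. Once $s,B_0,C$ are fixed,
so is $I+W_0=B_0b_C^{-1}u(-s)$, and
$$
I+u(s)Wu(-s)=(I+V)(I+W_0).
$$
This forces $|W_0|\lesssim g^{-\ell+j}$, hence $|VW_0|\lesssim g^{-\ell-j}$.
Therefore $([b^+]_\ell,s)$ nearly determines $C$, $[p(s)]_{\ell+j}$ and
$[p'(s)]_\ell$. By the chain rule,
\begin{equation}\label{eq:chain}
H([b^+]_\ell\,|\,s)\ge E(m,\ell-j)
+H\big([p(s)]_\ell,[p'(s)]_\ell\,|\,C,s\big)+T-o(n).
\end{equation}
For the last term we used that $([b]_\ell,s)$ nearly determines all the
preceding variables.

Take three copies $s_1,s_2,s_3$. The values $p(s_i)$ are linear forms in the
coefficients of $p$ whose determinant is a near unit. By Cramer's rule their
cells nearly determine that of $p$, and subadditivity of entropy gives
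\eqref{eq:slice2}. The three quantities
$$
Z_{il}=2p(s_i)+(s_l-s_i)p'(s_i)=Z_{li}\qquad(i\ne l)
$$
are also linear forms in the coefficients of $p$, with determinant
$\pm4\prod_{i<l}(s_i-s_l)$. Each pair $(p(s_i),p'(s_i))$ yields two of them.
Han's inequality
$$
H(U_1,U_2)+H(U_1,U_3)+H(U_2,U_3)\ge2H(U_1,U_2,U_3),
$$
applied to their cells given $(C,\bs)$, shows that the middle term of
\eqref{eq:chain} is at least $\frac23(E(m,\ell)-E(m,\ell-j))-o(n)$. This
proves \eqref{eq:slice1}.
\end{proof}

Because our sequence of systems is extremal, these inequalities must be
equalities at a suitable time.

\begin{lem}\label{lem:equal}
Let $j=2n$, $\ell=6n$ and $J=\ell+j=8n$. There is an even
$m\in[k-22n,k-21n]$ such that:

{\rm(i)} $H(c_m\,|\,y^{(m)})=1-o(1)$;

{\rm(ii)} $H([p]_J\,|\,[b]_\ell)=\omega j+o(n)$ and $T=\omega j/3+o(n)$;

{\rm(iii)} $H([p+Y]_J\,|\,[b]_\ell)\le\omega j+o(n)$ for every random
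$Y\in\varpi^\ell\cH_j$ that is independent of $y$.
\end{lem}

\begin{proof}
Call a pair $(m',\ell')$ {\it sharp\/} if $E(m',\ell')=\omega\ell'+o(n)$. For
parameters $m',j',\ell'$ as in Lemma~\ref{lem:slice}, that lemma and
\eqref{eq:lower} give
\begin{equation}\label{eq:mean}
\begin{split}
E(m'+j',\ell')&\ge H([b^+]_{\ell'}\,|\,s)\\
&\ge\frac13\sum_{i=-1}^1E(m',\ell'+ij')-o(n)\ge\omega\ell'-o(n).
\end{split}
\end{equation}
If $(m'+j',\ell')$ is sharp, then all these inequalities, and also
\eqref{eq:slice2}, are equalities up to $o(n)$. In particular the three pairs
$(m',\ell'+ij')$ are sharp.

The nonnegative numbers $1-H(c_i\,|\,y^{(i)})$ have sum $o(n)$. We can
therefore choose an even $j_0\in[n,2n]$ such that $m=k-20n-j_0$ satisfies (i).
Start from the sharp pair $(k,24n)$. Nine backward steps of length $2n$, each
lowering the scale, and one step of length $j_0$ show that $(m+j,\ell)$ is
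sharp. This gives (ii), along with
\begin{equation}\label{eq:increment}
E(m,J)-E(m,\ell)=\omega j+o(n).
\end{equation}

Six steps of length $2n$ and one of length $j_0$, all at scale $24n$, show
that $(m+J,24n)$ is sharp. Let $S$ be the block of length $J$ at time $m$.
Equality in the first line of \eqref{eq:mean} says that
$I(S;[b(z_{m+J})]_{24n})=o(n)$. By the first assertion of
Lemma~\ref{lem:slice}, it follows that $I(S;[u(S)b]_J)=o(n)$. Hence
$$
H([u(S)b]_J)\le H([u(S)b]_J\,|\,S)+o(n)\le E(m,J)+o(n).
$$
Now $Y\in\cH_J$ and $\#(\cH_J+\cH_J)\le(2g)^J$. By \eqref{eq:block},
$$
I(Y;[u(Y+S)b]_J)\le H(Y+S\,|\,y^{(m)})-H(S\,|\,y^{(m)})=o(n).
$$
Since also $I(S;(y^{(m)},Y))=o(n)$, we obtain
\begin{align*}
H([u(Y)b]_J)&\le H([u(Y+S)b]_J\,|\,S)+o(n)\\
&\le H([u(Y+S)b]_J\,|\,Y)+o(n)\le E(m,J)+o(n).
\end{align*}
As $|Y|\le g^{-\ell}$, the cell $[u(Y)b]_J$ nearly determines $[b]_\ell$.
Moreover $u(Y)bb_C^{-1}$ differs from $u(Y)+W$ by $\lesssim g^{-J}$, so the
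same cell nearly determines $[p+Y]_J$. Thus (iii) follows from
\eqref{eq:increment}.
\end{proof}

From now on $m,j,\ell,J$ are as in Lemma~\ref{lem:equal}. Fix an integer
$r\ge2$, on which implied constants may depend, and take copies
$\bs=(s_0,s_1,s_2,t_0,\dots,t_r)$ of $s$. Put
$$
\lambda_i=(s_0-t_i)\prod_{l\ne i}(s_1-t_l)\qquad(0\le i\le r).
$$
Let $Y_0$ be uniform on $\cH_j$, and let $Y_1,\dots,Y_r$ be uniform on the
elements of $\cH_j$ whose digits are all less than $A=\lceil g^{1/r}\rceil$.
We take these variables independent of each other and of everything else. The
next lemma rests on the fact that a combination of small digits is small in
$\R$ but is spread out modulo $g$.

\begin{lem}\label{lem:sumprod}
We have
$H\big(\big[\sum_{i=0}^r\lambda_iY_i\big]_j\,\big|\,\bs\big)\ge(2-2/r)j-o(n)$.
\end{lem}

\begin{proof}
Given $\bs$, the sum equals $\sum_{l<j}\varpi^lV_l$, where the $V_l$ are
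independent and distributed as $V=\kappa\sum_i\lambda_id_i$. Here
$d_0\in[0,g)$ and $d_1,\dots,d_r\in[0,A)$ are independent uniform integers.
The cell of the sum, together with $V_0,\dots,V_{l-1}$, leaves $O(1)$
possibilities for $[V_l]_1$. By the chain rule, the entropy in the lemma is at
least $j(H([V]_1\,|\,\bs)-o(1))$.

Let $U=\sum_{i\ge1}(\lambda_i)_gd_i\bmod g$. Given $\bs$, the pair
$([V]_1,d_0)$ determines $U$, and $U$ is independent of $d_0$. Hence
$$
H([V]_1\,|\,\bs)\ge1+H(U\,|\,\bs)-H(d_0\,|\,[V]_1,\bs).
$$
We estimate the last two terms through the first digits of the copies. By
Lemma~\ref{lem:equal}(i), their joint entropy is within $o(1)$ of the maximum.

The real part of $[V]_1$ leaves $O(\min\{g,A/|(\lambda_0)_\infty|\})$
possibilities for $d_0$. This is $O(A\prod g/(1+|c-c'|))$, where $(c,c')$ runs
over the pairs of first digits in the factors of $\lambda_0$. For uniform
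digits each factor $g/(1+|c-c'|)$ has mean $O(\log g)$. Thus \eqref{eq:gibbs}
gives $H(d_0\,|\,[V]_1,\bs)\le1/r+o(1)$.

For integers $a,a'$ and a uniform residue $z$ modulo $g$, the identity
$\gcd(t,g)=\sum_{d|\gcd(t,g)}\varphi(d)$ shows that $\gcd(az+a',g)$ has mean
at most $\tau(g)\gcd(a,a',g)$. By induction, if $f$ is a multilinear integer
polynomial in $r+2$ variables having a nonzero coefficient of absolute value
less than $A$, then $\gcd(f,g)$ has mean at most $\tau(g)^{r+2}A$. So $f$
vanishes modulo $g$ with probability at most $\tau(g)^{r+2}A/g$. This applies
to $\sum_{i\ge1}(d_i-d_i')\lambda_i$ whenever $(d_i)\ne(d_i')$, with variables
$s_0-s_1$ and $s_1-t_0,\dots,s_1-t_r$. For given $\bs$, let $\Pi$ be the
probability that two independent samples of $U$ agree. It depends only on the
first digits, and its mean over uniform first digits is at most
$$
A^{-r}+\tau(g)^{r+2}A/g=g^{-1+1/r+o(1)}.
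$$
By \eqref{eq:gibbs}, $H(U\,|\,\bs)\ge-\mathbb E\log_g\Pi\ge1-1/r-o(1)$, which
finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
For random vectors $U,Y$ over $K$ that are independent given
$([b]_\ell,\bs)$, put
$$
h(U)=H([U]_J\,|\,[b]_\ell,\bs),\qquad D(U,Y)=h(U+Y)-h(U).
$$
Up to $O(1)$, $D(U,Y)$ is the conditional mutual information between $Y$ and
$[U+Y]_J$. The data processing inequality therefore gives
\begin{align}
D(\phi U,\phi Y)&\le D(U,Y)+o(n),\label{eq:data}\\
D(U,Y+Y')&\le D(U,Y)+D(U,Y')+O(1).\label{eq:KV}
\end{align}
In \eqref{eq:data}, $\phi$ is a linear form determined by $\bs$ whose
coefficients lie in $[-1,1]\times\Z_g$ or are quotients of near units. In
\eqref{eq:KV}, which is the inequality of Kaimanovich and Vershik \cite{KV},
$U,Y,Y'$ are conditionally independent.

Put $\widetilde Y_i=\varpi^\ell Y_i$. Lemma~\ref{lem:equal} gives
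$D(p,\widetilde Y_i)\le o(n)$, so $D(p(s_1),\widetilde Y_i)\le o(n)$ by
\eqref{eq:data}. By Lemma~\ref{lem:equal}(ii), the vector
$U_i=(p(s_1),p(s_2),p(t_i))$ has $h(U_i)=\omega j+o(n)$, while each of its
coordinates has $h\le\omega j/3+o(n)$. Subadditivity now shows that
$$
D\big(U_i,(\widetilde Y_i,0,0)\big)\le o(n).
$$
By Lagrange interpolation, $p(s_0)$ is a linear form in $U_i$ whose first
coefficient is
$$
\frac{(s_0-s_2)(s_0-t_i)}{(s_1-s_2)(s_1-t_i)}=\zeta\lambda_i,\qquad
\zeta=\frac{s_0-s_2}{(s_1-s_2)\prod_{l=0}^r(s_1-t_l)}.
$$
Hence $D(p(s_0),\zeta\lambda_i\widetilde Y_i)\le o(n)$ for each $i$. By
\eqref{eq:KV} and Lemma~\ref{lem:sumprod},
$$
\frac{\omega j}3+o(n)
\ge h\Big(p(s_0)+\zeta\sum_i\lambda_i\widetilde Y_i\Big)
\ge h\Big(\sum_i\lambda_i\widetilde Y_i\Big)-o(n)
\ge\Big(2-\frac2r\Big)j-o(n).
$$
Thus $\omega\ge6-6/r$ for every $r$, contrary to our assumption.
\end{proof}

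\section{Exponential Sums over Palindromes}

\begin{thm}\label{thm:auto}
There are absolute constants $g_0$ and $\delta_0>0$ with the following
property. Let $g\ge g_0$ and $x=g^L$, and let $F$ have level
$N\le x^{\delta_0}$ and size $H$. Suppose that
$$
F(b_x(\alpha))=x^{-1/2}\sum_{n\in\Z}a(n)e(n\alpha),
$$
where the series converges absolutely and $|a(n)|\le H$. Then, uniformly for
real $x'$ and $\beta$,
$$
\sum_{n\in\cP_L,\ n\le x'}a(n)e(n\beta)\ll Hx^{1/2-\delta_0}.
$$
\end{thm}

\begin{proof}
We may assume that $H=1$ and that $L$ is large. Since $\beta$ is arbitrary,
the condition $n\le x'$ can be removed by completion, at the cost of a factor
$\log x$. Let $\eps$ be a small absolute constant for which
Proposition~\ref{prop:cells} holds with $\eta=1/10$. With $L=2k+\nu$ as in
Section~2, put
$$
r=\lfloor\eps k/3\rfloor,\quad R=g^r,\quad\ell_0=3r,\quad
Z=g^{\eps\ell_0}\asymp x^{\eps^2/2},\quad B=(c_0\log g)^r.
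$$
Taking $\delta_0$ small and $g_0$ large, we have $N\le Z$ and $B\le R^{1/2}$.

We first restrict $a(n)$ to integers whose outer digits are nearly symmetric;
such integers also appear in \cite{JK,Tu}. Fix a smooth $V:\R\to[0,1]$ that
is supported on $[-1,2]$ and equals $1$ on $[0,1]$. Let $n_0$ run over the
numbers $\sum_{t<r}a_tv_t$ with $0\le a_t<g$, which form a complete residue
system modulo $R$, and put
$$
Q(n)=\sum_{n_0\equiv n\ (\mathrm{mod}\ R)}V\big((n-n_0)R/x\big).
$$
Then $Q=1$ on $\cP_L$ and $\sum_nQ(n)^2\ll x/R$. By Fourier inversion,
$$
Q(n)=\sum_{j=0}^{R-1}\int_\R\Omega(j,\theta)\,
e\Big(\frac{nj}R+\frac{n\theta}x\Big)d\theta,\quad
\Omega(j,\theta)=\frac{\widehat V(\theta/R)}{R^2}
\sum_{n_0}e\Big(-\frac{n_0j}R-\frac{n_0\theta}x\Big).
$$
Lemma~\ref{lem:w} gives
$\sum_j|\Omega(j,\theta)|\le BR^{-1}|\widehat V(\theta/R)|$. Hence the function
$$
G(b)=\sum_{j=0}^{R-1}\int_\R\Omega(j,\theta)\,
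F\big(u(\theta)\,b\,u(j/R)\big)\,d\theta
$$
is $O(B)$, and it has level $N'=NR^3$ and size $O(BR^2)$. Moreover
$$
G(b_x(\alpha))=x^{-1/2}\sum_na(n)Q(n)e(n\alpha).
$$
If $\eps$ is small enough, Parseval's identity and Lemma~\ref{lem:horo},
applied to $|G|^2$, give
\begin{equation}\label{eq:L2}
\int|G|^2\,d\mu_{N'}\ll R^{-1}.
\end{equation}

For $y\in\cH_k$ put $\alpha(y)=g^{-k}(g^{-\nu}y_\infty-y_g)$. We claim that,
uniformly in $\theta\in\R$,
\begin{equation}\label{eq:avg}
g^{-k}\sum_{y\in\cH_k}\big|G(b_x(\theta+\alpha(y)))\big|\ll BL^2/Z.
\end{equation}
Take $z_0=(b_{g^\nu}(g^k\theta),I)\Lambda$. By Lemma~\ref{lem:cusp}, we have
$z_k(y)=(b_x(\theta+\alpha(y)),I)\Lambda$, and those $y$ for which some
$z_m(y)$ has height greater than $Z$ contribute $O(BL^2/Z)$. Let $\cS$ consist
of the remaining $y$ for which the summand is at least $R^{-1/4}$. It is
enough to show that $\#\cS<g^k/Z$.

If this fails, Proposition~\ref{prop:cells} provides at least $R^{17.7}$
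elements of $\cS$ with distinct cells $[b(z_k(y))]_{\ell_0}$. For each of them
we have $b(z_k(y))=(b,\gamma)$, where $\gamma\in\SL(\Z)$, $|b|\le Z$ and
$b_x(\theta+\alpha(y))=b\gamma^{-1}$. Consider the sets
$$
\{vb\gamma^{-1}\Gamma(N')\,|\,v\in\SL(\R),\ |v-I|\le R^{-3}\}.
$$
On each of them $|G|\ge R^{-1/4}/2$. Since $Z^2R^{-3}$ is small, each is an
injective image of the ball of matrices $v$, and so has measure
$\gg R^{-9}N'^{-3}\ge R^{-18}Z^{-3}$. If the sets for $(b,\gamma)$ and
$(b',\gamma')$ meet, then for some $\gamma_0\in\SL(\Z)$ with
$|\gamma_0|\ll Z^2$ we have
$$
b'=b\gamma_0+O(ZR^{-3}),\qquad\gamma'\equiv\gamma\gamma_0\pmod{R^3}.
$$
As the cells are distinct, each set meets only $O(Z^{O(1)})$ others.
Consequently the integral in \eqref{eq:L2} is
$\gg R^{17.7-18-1/2}Z^{-O(1)}=R^{-0.8-O(\eps)}$. This is a contradiction for
small $\eps$, and \eqref{eq:avg} is proved.

If $i=k-1-t$, then modulo $1$ the numbers $\alpha(y)g^t$ and
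$\alpha(y)g^{L-1-t}$ lie within $1/g$ of $-c_i/g$ and $c_i/g$ respectively.
Thus $\|\alpha(y)v_t\|\le2/g$, and
$\Phi_L(\alpha+\alpha(y))\le c_2^k\Phi_L(\alpha)$ with $c_2$ absolute. Summing
over the digits of $n$ shows that
$\sum_{n\in\cP_L}e(n\alpha)\ll g^k\Phi_L(\alpha)$. Therefore
$$
\sum_{n\in\cP_L}a(n)e(n\beta)\ll
x^{1/2}g^k\int_0^1\Phi_L(\alpha)\,|G(b_x(\alpha+\beta))|\,d\alpha.
$$
Replace $\alpha$ by $\alpha+\alpha(y)$ and average over $y$. By \eqref{eq:avg}
and Lemma~\ref{lem:w}(iii), the right side is
$$
\ll x^{1/2}(c_0c_2\log g)^kBL^2/Z\ll x^{1/2-\eps^2/4}
$$
when $g$ exceeds an absolute constant.
\end{proof}

\begin{cor}\label{cor:cusp}
Let $f(z)=\sum_{n\ge1}\lambda(n)n^{(l-1)/2}e(nz)$ be a holomorphic cusp form
of weight $l$ for $\SL(\Z)$. If $g\ge g_0$, then
$\sum_{n\in\cP(x)}\lambda(n)\ll_fx^{1/2-\delta_0/2}$.
\end{cor}

\begin{proof}
Let $F(b)$ be the complex conjugate of $(ci+d)^{-l}f(b^{-1}i)$, where $(c,d)$
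is the bottom row of $b^{-1}$. It has level $1$ and size $O_f(1)$. For $x=g^L$
its coefficients are
$a(n)=\overline{\lambda(n)}(n/x)^{(l-1)/2}e^{-2\pi n/x}$, and these are at most
$x^{o(1)}$ in modulus by Deligne's bound $\lambda(n)\ll_f\tau(n)$. Apply the
theorem, remove the weight by partial summation, and sum over $L$.
\end{proof}

Fractions with denominators below the square root are handled by a positivity
argument. The use of two consecutive $v_t$ in the next proof follows
\cite{Co,TP}. An asterisk restricts a sum to reduced residues.

\begin{lem}\label{lem:farey}
For $C\ge1$ and $\beta\in M^{-1}\Z$, put
$$
\Sigma=\frac1C\sum_{\substack{C<c\le2C\\\gcd(c,M)=1}}\
\sideset{}{^*}\sum_{h\bmod c}\Psi_L(h/c+\beta).
$$
Then $\Sigma\ll g^{\eps L}+Cg^{-k}(c_0\log g)^k$ for every $\eps>0$. If
$0<\eta<1$, if $g$ is large in terms of $\eta$, and if $C\le g^{(1-\eta)k}$,
then $\Sigma\ll C^{-\sigma}\exp(-\sigma\sqrt L)$.
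\end{lem}

\begin{proof}
By Lemma~\ref{lem:w}(ii), $\Phi_L(\alpha)$ is the expectation of $e(\alpha n)$
for a random integer $n$ with $\mathbb E|n|\ll g^L$. Hence
$c^{-1}\sum_{h\bmod c}\Phi_L(h/c+\beta)$ is at most the probability that
$c\,|\,n$. Sum this over $c\le2C$. Nonzero $n$ contribute $O(g^{\eps L})$ by
the divisor bound, and $n=0$ has probability $\int_0^1\Phi_L$. This proves the
first bound, even with $\Phi_L$ in place of $\Psi_L$.

For the second bound we may assume $k\ge2$. Let $\alpha=h/c+\beta$, and call
an index $0\le t<k-1$ {\it active\/} if $\|g^t(g^2-1)\alpha\|\ge1/(2g)$. Since
$gv_{t+1}-v_t=g^t(g^2-1)$, for active $t$ one of $\|\alpha v_t\|$ and
$\|\alpha v_{t+1}\|$ is at least $1/(2g(g+1))$. By Lemma~\ref{lem:w}(i) and
compactness,
$$
\Psi_L(\alpha)\le e^{-\sigma A(\alpha)}\Phi_L(\alpha),
$$
where $A(\alpha)$ is the number of active indices. Put $\theta=\eta/20$. By
the first paragraph, with $\eps$ small in terms of $g$ and $\eta$, the terms
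with $A(\alpha)\ge\theta k$ contribute $O(e^{-\sigma L})$.

Let $l=\min\{k-1,\lfloor2\log_gC\rfloor+1\}$. If $A(\alpha)<\theta k$, then
some run of $l$ consecutive indices, starting at $t$ say, contains at most
$4\theta l$ active ones. All but $4\theta l$ of the first $l$ digits of the
fractional part of $g^t(g^2-1)\alpha$ are then $0$ or $g-1$. That fractional
part thus lies in one of at most $3^lg^{4\theta l}\le g^{5\theta l}$ intervals
of length $g^{-l}$. For fixed $t$, these fractional parts are at least
$(2C)^{-2}$ apart. So the number of such $\alpha$ is
$$
\ll kg^{5\theta l}(1+C^2g^{-l})\ll kC^{1-\eta/2}.
$$
Each $g^t(g^2-1)\alpha$ is a nonintegral rational with denominator at most
$2CM$, and at an inactive index its distance to $\Z$ is multiplied by $g$.
Hence $A(\alpha)+1\gg k/\log2C$. These terms therefore contribute
$O(kC^{-\eta/2}\exp(-\sigma k/\log2C))$, which suffices.
\end{proof}

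Fix a set of residue classes modulo $M$, and let $\cA(y)$ consist of the
elements of $\cP(y)$ that lie in these classes. We abbreviate
$\cE(x)=x^{1/2}\exp(-\sigma\sqrt{\log x})$.

\begin{prop}\label{prop:small}
Let $0<\eta<1/4$, let $g$ be large in terms of $\eta$, and put
$$
T(c)=\max_{y\le x}\sideset{}{^*}\sum_{h\bmod c}
\Big|\sum_{n\in\cA(y)}e(hn/c)\Big|.
$$
Then
$$
\sum_{\substack{1<c\le x^{1/2-\eta}\\\gcd(c,M)=1}}\frac{\tau(c)^3T(c)}c
\ll\cE(x).
$$
\end{prop}

\begin{proof}
Palindromes of a given length are ordered lexicographically by their outer
digits. An initial segment is therefore a disjoint union, over $i\ge1$, of at
most $g$ sets in which $i$ digits at each end are fixed and the others form an
arbitrary symmetric string. Detecting the classes modulo $M$ by additive
characters, we obtain, uniformly for $y\le x$,
$$
\sum_{n\in\cA(y)}e(n\alpha)\ll
\sum_{0\le i,L\le\log_gx+1}\ \sum_{j\bmod M}g^{L/2}\Psi_L(g^i\alpha+j/M).
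$$
Multiplication by $g^i$ permutes the reduced fractions $h/c$. Split the sum
over $c$ into dyadic ranges. If $g^L\ge x^{1-\eta}$, we use the second bound of
Lemma~\ref{lem:farey} with $\eta/2$ in place of $\eta$; the factor
$C^{-\sigma}$ absorbs $\tau(c)^3$. For smaller $L$ the first bound gives
$g^{L/2}\Sigma\ll x^{1/2-\eta/4}$.
\end{proof}

\section{Distribution of Palindromes}

In this section all moduli $c,d,q$ are coprime to $M$. Put
$$
\Delta(y,d)=\#\{n\in\cA(y)\,|\,n\equiv0\pmod d\}-\frac{\#\cA(y)}d.
$$
Let $r_c(n)$ denote the Ramanujan sum. Thus $d^{-1}\sum_{c|d}r_c(n)$ is the
indicator of the condition $d\,|\,n$, and $|r_c(n)|\le\gcd(c,n)$. We begin with
an auxiliary estimate below the square root.

\begin{prop}\label{prop:below}
If $0<\eta<1/4$ and $g$ is large in terms of $\eta$, then
$$
\sum_{d\le x^{1/2-\eta}}\tau(d)^3\max_{y\le x}|\Delta(y,d)|\ll\cE(x).
$$
\end{prop}

\begin{proof}
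We have $|\Delta(y,d)|\le d^{-1}\sum_{c|d,\,c>1}T(c)$. Interchange the sums
and apply Proposition~\ref{prop:small}.
\end{proof}

The following theorem is our main result.

\begin{thm}\label{thm:main}
There are absolute constants $g_1$ and $\delta>0$ such that, for every base
$g\ge g_1$,
$$
\sum_{q\le x^\delta}\tau(q)^2\max_{y\le x}\ \max_{D\le x^{1/2+\delta}}
\Big|\sum_{d\le D,\ q|d}\Delta(y,d)\Big|
\ll x^{1/2}\exp(-\sigma\sqrt{\log x}),
$$
where $q$ and $d$ run over integers coprime to $M$.
\end{thm}

\begin{proof}
Let $\delta$ be a small multiple of $\delta_0$, and put $D_0=x^{1/2-\delta}$.
Proposition~\ref{prop:below} handles the terms with $d\le D_0$. Bound the
indicator of $(D_0,D]$ above and below by functions $W:\R\to[0,1]$ that have
Lipschitz constant $x^{2\delta-1/2}$ and agree with it except within
$x^{1/2-2\delta}$ of the endpoints. The two resulting values of
$\sum_{q|d}W(d)/d$ differ by $O(x^{-\delta}/q)$. As the counts of multiples are
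nonnegative, it suffices to treat $\sum_{q|d}W(d)\Delta(y,d)$, where $W$ and
$y$ may depend on $q$.

Let $\rho(t)$ be $0$ for $t\le D_0/2$, be $1$ for $t\ge D_0$, and be linear in
between. Let $\chi$ be the indicator of the multiples of $q$ that are coprime
to $M$, and put
$$
a(n)=\sum_d\frac{\chi(d)W(d)}d\sum_{c|d}\rho(c)r_c(n).
$$
Expand the condition $d\,|\,n$ in Ramanujan sums. The term $c=1$ gives the
expected count, so
$$
\sum_{q|d}W(d)\Delta(y,d)=\sum_{n\in\cA(y)}a(n)
+O\Big(\log x\sum_{1<c\le D_0}\frac{T(c)}{\operatorname{lcm}(c,q)}\Big).
$$
Since $\sum_{q\le x}\tau(q)^2/\operatorname{lcm}(c,q)\ll\tau(c)^3(\log x)^4/c$,
the error terms contribute $O(\cE(x))$ by Proposition~\ref{prop:small}. It
remains to prove that
\begin{equation}\label{eq:minor}
\sum_{n\in\cA(y)}a(n)\ll x^{1/2-2\delta}.
\end{equation}

We have $|a(n)|\le x^{o(1)}$ for $1\le n\le2gx$, so we may discard the terms
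with $n\le x^{1-6\delta}$. Consider $n\in\cP_L$, where
$X=g^L\in[x^{1-6\delta},gx]$. Fix a smooth function $V$ that is supported on
$[1/(2g),2]$ and equals $1$ on $[1/g,1]$. Write $d=tc$ and apply Poisson
summation in $n$. This gives
$$
X^{-1/2}\sum_nV(n/X)a(n)e(n\alpha)=F(b_X(\alpha)),
$$
where
$$
F(b)=\sum_{t\ge1}\ \sum_{\substack{(h,c)\in\Z^2\\\gcd(h,c)=1}}
\chi(tc)\,\phi_t\Big(b\binom hc\Big),\qquad
\phi_t\binom\xi\zeta=\frac{W(X^{1/2}t\zeta)\,\rho(X^{1/2}\zeta)}{t\zeta}\,
\widehat V\Big(-\frac\xi\zeta\Big).
$$
The function $F$ is right invariant under $\Gamma(qM)$, since that group
permutes the primitive vectors and preserves them modulo $qM$. The function
$\phi_t$ vanishes unless $t\le x^{O(\delta)}$ and
$x^{-O(\delta)}\le\zeta\le x^{O(\delta)}$. It is Lipschitz, and both it and its
gradient are $\ll x^{O(\delta)}(1+|\xi|+|\zeta|)^{-5}$.

Any unimodular lattice has $O(Y^2)$ primitive vectors of length at most $Y$,
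for $Y\ge1$, because two such vectors that are not parallel make an angle of
at least $Y^{-2}$. It follows that $F$ has level $qM$ and size
$x^{O(\delta)}$. Theorem~\ref{thm:auto}, with $\beta\in M^{-1}\Z$, bounds the
contribution of $\cP_L$ to \eqref{eq:minor} by $x^{1/2-\delta_0+O(\delta)}$.
This proves \eqref{eq:minor} when $\delta$ is small enough.
\end{proof}

\section{Divisors of Palindromes}

In this section $g$ exceeds a suitable absolute constant and $x$ is large in
terms of $g$. Put $\vartheta=\varphi(M)/M$, and let $\gamma$ be Euler's
constant.

\begin{thm}\label{thm:tau}
We have
$$
\sum_{n\in\cP^*(x)}\tau(n)=\vartheta\sum_{n\in\cP^*(x)}
\Big(\log n+2\gamma+2\sum_{p|M}\frac{\log p}{p-1}\Big)
+O\big(x^{1/2}\exp(-\sigma\sqrt{\log x})\big).
$$
\end{thm}

\begin{proof}
Let $\xi=\exp(-\frac12\sigma\sqrt{\log x})$, with $\sigma$ as in
Theorem~\ref{thm:main}. The terms with $n\le x^{1/2}$ are negligible. Split
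$(x^{1/2},x]$ into $O(\xi^{-1}\log x)$ intervals $(y,y']$ with
$y'\le(1+\xi)y$. For $n\in(y,y']$, the number $\tau(n)$ lies between the
values of $2\#\{d\le D\,|\,d\text{ divides }n\}$ at $D=\sqrt y$ and at
$D=\sqrt{y'}$. For either value of $D$,
$$
2\sum_{\substack{d\le D\\\gcd(d,M)=1}}\frac1d
=\vartheta\Big(\log n+2\gamma+2\sum_{p|M}\frac{\log p}{p-1}\Big)+O(\xi).
$$
Now apply Theorem~\ref{thm:main} with $q=1$ at both ends of each interval.
\end{proof}

From here on, $\cA$ denotes either $\cP^*(x)$ or its subset of integers
congruent to $1$ modulo $4$, and $X=\#\cA$.

\begin{lem}\label{lem:count}
We have $X\asymp x^{1/2}$.
\end{lem}

\begin{proof}
It suffices to find $\gg g^{L/2}$ elements of $\cP_L$ congruent to $1$ modulo
$g^2(g^2-1)$ when $L\equiv1\pmod4$ is large. Take $a_0=1$ and $a_1=0$. Reserve
the middle digit and $g$ further symmetric pairs of digits in even positions.
Modulo $g^2-1$ the middle digit has weight $1$ and each pair has weight $2$,
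so the reserved digits can produce any residue. All other pairs can be chosen
freely.
\end{proof}

Call an integer {\it $z$-rough\/} if it has no prime factor less than $z$. For
large $z$, the linear sieve \cite[Chapters 11 and 12]{FI} provides weights
$\lambda_e^\pm\in[-1,1]$, supported on integers $e\le z^3$ coprime to $M$, with
the following properties. For $n$ coprime to $M$, the sums
$\sum_{e|n}\lambda_e^\pm$ bound the indicator of $z$-roughness from above and
below, and
\begin{equation}\label{eq:sieve}
\sum_e\frac{\lambda_e^\pm}e\asymp\frac1{\vartheta\log z}
\end{equation}
with absolute constants. We combine these weights with the following
consequence of Theorem~\ref{thm:main}. If $q=me\le x^\delta$ is coprime to
$M$, and if $x^{1/3}\le D_1<D_2\le x^{1/2+\delta}/m$, then
\begin{equation}\label{eq:pairs}
\sum_{\substack{D_1<d\le D_2\\e|d}}\#\{n\in\cA\,|\,n\equiv0\pmod{md}\}
=\frac{\vartheta X}q\log\frac{D_2}{D_1}+O(E_q),
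\end{equation}
where $\sum_q\tau(q)^2E_q\ll\cE(x)$.

\begin{lem}\label{lem:middle}
Fix $0<\eta\le\delta/100$, and let $\cI=(x^{1/2-3\eta},x^{1/2+\eta}]$. The
following bounds hold with absolute implied constants once $x$ is large in
terms of $g$ and $\eta$.

{\rm(i)} The number of $n\in\cA$ with a prime factor in $\cI$ is $O(\eta X)$.

{\rm(ii)} Let $\cM$ be a set of positive integers up to $x^{4\eta}$ that are
coprime to $M$, with $1\in\cM$. The number of $n\in\cA$ of the form
$mp_1p_2$, where $m\in\cM$ and $p_1\le p_2$ are primes with $p_1\in\cI$, is
$$
O\Big(\frac{\eta X}{\vartheta\log x}\sum_{m\in\cM}\frac1m\Big).
$$
\end{lem}

\begin{proof}
Put $z=x^{\delta/20}$, and recall that $\delta$ is absolute. For (i), count the
$z$-rough divisors $d\in\cI$ using the weights $\lambda^+_e$. By
\eqref{eq:pairs} and \eqref{eq:sieve}, their number is
$O(\eta X\log x/\log z)$.

For (ii), count the triples $(n,m,d)$ with $md\,|\,n$ and $d\in\cI$ for which
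both $d$ and $n/(md)$ are $z$-rough. Insert the weights
$\lambda^+_{e_1}\lambda^+_{e_2}$, with $e_1\,|\,d$ and $me_2d\,|\,n$. Formula
\eqref{eq:pairs} applies with $q=me_2e_1$, and each $q$ arises at most
$\tau(q)^2$ times. The count is therefore at most
$$
4\eta\,\vartheta X\log x\,\Big(\sum_e\frac{\lambda_e^+}e\Big)^2
\sum_{m\in\cM}\frac1m+O(\cE(x)).\qedhere
$$
\end{proof}

Let $P^+(n)$ be the largest prime factor of $n$. The first part of the next
proof uses Chebyshev's method, as in \cite{Ho2}.

\begin{thm}\label{thm:largest}
There are absolute constants $\eta,c>0$ such that
\begin{align*}
\#\{n\in\cP^*(x)\,|\,P^+(n)>x^{1/2+\eta}\}&\ge\tfrac17\,\#\cP^*(x),\\
\#\{n\in\cP^*(x)\,|\,P^+(n)\le x^{1/2-\eta}\}&\ge c\,\#\cP^*(x).
\end{align*}
\end{thm}

\begin{proof}
Take $\cA=\cP^*(x)$. Let $\eta$ be a small absolute constant, and let $g$ be
large enough for Proposition~\ref{prop:below}. By Lemma~\ref{lem:count},
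$\sum_{n\in\cA}\log n=(1+o(1))X\log x$. We bound the contribution of the
primes $p\le x^{1/2-\eta}$ to this sum.

For $p\le x^{1/4-\eta}$, let $p^j$ be the largest power of $p$ up to
$x^{1/2-\eta}$. Then $j\ge2$ and $p^j>x^{1/4}$, so $\sum_pp^{-j}\ll x^{-1/8}$.
The contribution of $p$ to $\log n$ is at most $\log p$ for each $i\le j$ with
$p^i\,|\,n$, plus $\log x$ if $p^j\,|\,n$. By Proposition~\ref{prop:below},
these primes contribute at most $(1/4-\eta+o(1))X\log x$.

Any prime $p$ divides $n$ at most $\lfloor\log x/\log p\rfloor$ times. By the
same proposition, the primes in $(x^{1/4-\eta},x^{1/2-\eta}]$ contribute at
most
$$
(1+o(1))X\log x\int_{1/4-\eta}^{1/2}\lfloor1/t\rfloor\,dt
=\big(\tfrac7{12}+4\eta+o(1)\big)X\log x.
$$
Hence at least $(1/6-3\eta-o(1))X$ elements of $\cA$ have a prime factor
exceeding $x^{1/2-\eta}$. For small $\eta$, the first assertion follows from
Lemma~\ref{lem:middle}(i).

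For the second assertion, count the triples $(n,p,d)$ with $n\in\cA$ and
$pd\,|\,n$, where $p\in(x^{3\eta},x^{4\eta}]$ is prime and
$d\in(x^{1/2-2\eta},x^{1/2-\eta}]$ is $x^\eta$-rough. The weights
$\lambda_e^-$ and \eqref{eq:pairs} show that there are $\gg X$ of them, with an
absolute constant. Each $n$ occurs at most $\eta^{-1}2^{1/\eta}$ times, and
each of $p$, $d$ and $n/(pd)$ is at most $x^{1/2-\eta}$.
\end{proof}

Our last proof follows the pattern of Iwaniec's work \cite{Iw1} on primes of
the form $a^2+b^2+1$.

\begin{thm}\label{thm:squares}
We have
$$
\#\{n\in\cP^*(x)\,|\,\text{\rm $n$ is a sum of two squares}\}
\asymp\frac{\#\cP^*(x)}{\sqrt{\log x}},
$$
where the implied constants depend only on $g$.
\end{thm}

\begin{proof}
An odd sum of two squares is $1$ modulo $4$, so we take
$\cA=\{n\in\cP^*(x)\,|\,n\equiv1\pmod4\}$. We sift by the primes
$p\equiv3\pmod4$ that do not divide $M$.

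For the upper bound, remove those $n$ that such a prime divides exactly once.
For squarefree $d$, the number of $n\in\cA$ that every $p\,|\,d$ divides
exactly once is
$$
X\prod_{p|d}\Big(\frac1p-\frac1{p^2}\Big)+\sum_{e|d}\mu(e)\Delta(x,de).
$$
An upper bound sieve of level $x^{1/5}$, together with
Proposition~\ref{prop:below}, gives the bound $O(X/\sqrt{\log x})$.

For the lower bound, let $\eta$ be a small absolute constant, and put
$$
z=x^{1/2-2\eta},\qquad s=\frac{1/2-\eta}{1/2-2\eta},\qquad
V=\prod_{\substack{p<z,\ p\nmid M\\p\equiv3\ (\mathrm{mod}\ 4)}}
\Big(1-\frac1p\Big).
$$
Apply the half-dimensional sieve (\cite{Iw2}; see also
\cite[Theorem 11.13]{FI}) with level $z^s=x^{1/2-\eta}$. Its remainder is
bounded by Proposition~\ref{prop:below}. The number of $n\in\cA$ with no prime
factor $p\equiv3\pmod4$ less than $z$ is then at least $(f(s)+o(1))XV$, where
$$
f(s)=\Big(\frac{e^\gamma}{\pi s}\Big)^{1/2}\int_1^s\frac{dt}{\sqrt{t(t-1)}}
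\gg\eta^{1/2}.
$$
Since $n\equiv1\pmod4$ and $z^3>x$, such an $n$ is either a sum of two squares
or of the form $mp_1p_2$, where $z\le p_1\le p_2$ and $m\le x^{4\eta}$ is
composed of primes $p\equiv1\pmod4$ with $p\nmid M$. By Mertens' theorem for
arithmetic progressions, the sum of $1/m$ over all such $m$ is
$$
\ll\eta^{1/2}\prod_{\substack{p<z,\ p\nmid M\\p\equiv1\ (\mathrm{mod}\ 4)}}
\Big(1-\frac1p\Big)^{-1}\ll\eta^{1/2}\,V\vartheta\log x.
$$
By Lemma~\ref{lem:middle}(ii), only $O(\eta^{3/2}XV)$ elements are of the
second kind. The implied constants in this paragraph are absolute for large
$x$. For small enough $\eta$ we are thus left with $\gg\eta^{1/2}XV$ sums of
two squares, and $V\gg(\log x)^{-1/2}$.
\end{proof}

\section{Remarks and Open Problems}

Proposition~\ref{prop:cells} was proved by a limiting argument, and we have
not computed $\delta$ or $g_1$. In particular, we make no claim about bases
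such as $2$ and $10$. The obstacle is the factor $(c_0c_2\log g)^k$ at the end
of the proof of Theorem~\ref{thm:auto}. We expect the results of Section~6 to
hold in every base.

Some property special to the integers is needed in these questions. Over a
finite field, an irreducible factor of a palindromic polynomial always occurs
together with its reciprocal, so divisibility by different primes is far from
independent. In the proof of Proposition~\ref{prop:cells}, that property
enters through the small digits of Lemma~\ref{lem:sumprod}.

Our results do not produce prime palindromes, and the problem of their
infinitude, raised in \cite{BHS}, remains open. We also do not obtain
palindromes with at most two prime factors, a goal proposed in \cite{TP}. A
natural route to that goal would be a version of Theorem~\ref{thm:main} with
sieve weights attached to $d$ and with a sufficiently large explicit value of
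$\delta$.

\end{document}
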